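\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bo}{\partial M}
\renewcommand{\d}{\mathrm{d}}

\title[Instability of travel time tomography]{Exponential instability of travel time tomography on Riemannian surfaces with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the non-linear problem of recovering a metric, or a sound speed, from the lengths and the exit data of its geodesics, on non-trapping surfaces with strictly convex boundary. We prove that this problem is H\"older stable near a metric if and only if the metric has no conjugate points. One pair of conjugate points, of any type, makes it exponentially unstable: every $C^k$ neighborhood of the metric contains pairs of conformal metrics at an arbitrarily small distance $\eps>0$ modulo isometries whose lens data differ by at most $\exp(-\eps^{-1/(1000k)})$. For a generic metric with conjugate points, H\"older estimates fail even if one of the two metrics is kept fixed. These results follow from a construction of loops of oscillating conformal factors along which the lens data are almost constant.
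\end{abstract}

\maketitle

\section{Introduction}

This paper is about the effect of conjugate points on the stability of travel time tomography in two dimensions. Let $(M,g)$ be a smooth compact connected oriented surface with strictly convex boundary. We assume throughout that it is non-trapping, i.e., that all maximal geodesics have finite length. For a unit vector $\zeta$ at $\bo$ pointing inward, let $\ell_g(\zeta)$ be the length of the geodesic issued from $\zeta$, and let $L_g(\zeta)$ be its exit vector. The \textit{lens rigidity problem} asks to recover $g$ from the \textit{lens data} $(L_g,\ell_g)$, up to a diffeomorphism fixing $\bo$. For $g=c^{-2}\d x^2$, it is the inverse kinematic problem of seismology. Set
\begin{equation}\label{1.1}
\begin{split}
\dist(g_1,g_2)&=\inf_\Theta\|\Theta^*g_2-g_1\|_{C^0},\\
\delta_m(g_1,g_2)&=\|L_{g_1}-L_{g_2}\|_{C^m}+\|\ell_{g_1}-\ell_{g_2}\|_{C^m},
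\end{split}
\end{equation}
where $\Theta$ runs over the diffeomorphisms of $M$ fixing $\bo$ pointwise. We study the following \textit{stability problem}: for which $g$ is there an estimate
\begin{equation}\label{1.2}
\dist(g_1,g_2)\le C\,\delta_m(g_1,g_2)^\mu,\qquad \mu>0,
\end{equation}
for all $g_1$, $g_2$ in some $C^k$ neighborhood of $g$?

If there are no conjugate points, $g$ is called simple, and the problem is well understood. Mukhometov \cite{Mu} proved uniqueness and stability in a conformal class. Pestov and Uhlmann \cite{PU} proved Michel's conjecture \cite{Mi} for surfaces. Estimate \eqref{1.2} follows from the work of Stefanov and Uhlmann \cite{SU05}, combined with the solenoidal injectivity proved in \cite{Sh}, see also \cite{PSU13}.

With conjugate points, the known stability results on surfaces concern the linearization. In a conformal class, this is the geodesic X-ray transform $X_g$. Stefanov and Uhlmann \cite{SU12} showed that it loses derivatives at fold caustics. Monard, Stefanov and Uhlmann \cite{MSU} showed that singularities placed at two interior conjugate points of any type can cancel completely in $X_gf$, so that $X_g$ has no stability estimate in any Sobolev norms. Further results in this direction can be found in \cite{HMS,HU}. The stability of the non-linear problem for general non-simple metrics was singled out as open by Bao and Zhang \cite{BZ}.

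The linear result does not decide whether \eqref{1.2} holds. A stable linearization gives H\"older stability \cite{SU09}, but an unstable one need not destroy it. If $X_gf$ is negligible, the lens data of $g$ and $e^{2\eps f}g$ still differ by a term quadratic in $\eps$, and this is compatible with \eqref{1.2} for small $\mu$. The quadratic term has a non-oscillating part, which has no reason to be in the range of $X_g$. The usual way to prove non-linear instability is the entropy method of Mandache \cite{Ma}, developed further in \cite{KRS}, see also \cite{BLOS}. It relies on a smoothing property of the forward map, global or microlocal. Here every singularity of the conformal factor, taken alone, is visible in the data.

We show that \eqref{1.2} holds near $g$ \textit{if and only if $g$ is simple}, see Theorem~\ref{thm_iff}. If $g$ is not simple, then every $C^k$ neighborhood of $g$, $k\ge2$, contains pairs of metrics conformal to $g$ for which $\dist(g_1,g_2)$ is positive and arbitrarily small, and
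\begin{equation}\label{1.3}
\delta_m(g_1,g_2)\le\exp\left(-\dist(g_1,g_2)^{-1/(1000k)}\right),
\end{equation}
see Theorem~\ref{thm_exp}. The modulus of continuity of the inverse problem is therefore at best a power of $|\log\delta|^{-1}$, whatever the a priori number of derivatives. The type of the conjugate points plays no role, and they are allowed to lie on $\bo$, a case left open in \cite{MSU}. For a generic non-simple $g$, \eqref{1.2} fails even with $g_1=g$ fixed, see Corollary~\ref{cor_gen}.

The idea is to compare two perturbations of $g$ with each other, and not with $g$. We place a conformal factor oscillating with a phase $\lambda\varphi+\vt$ near each of two conjugate points, and let $\vt$ go around the circle. The part of the data which does not oscillate cannot be removed, but it does not depend on $\vt$. All other harmonics can be removed at the second point. The first step of that removal is the linear cancellation found in \cite{MSU}. Guillemin's construction of Zoll metrics \cite{Gu} is an earlier example in which the kernel of a ray transform is turned into a non-linear deformation. We also use a version of Neishtadt's exponential averaging theorem \cite{Ne}, see \cite{RS} for Gevrey classes. All that we need for \eqref{1.3} is proved below.

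We do not prove a logarithmic upper bound, and the constant $1000$ is not optimized. We do not address uniqueness, either. For real analytic metrics, lens rigidity is studied in \cite{Va}, and the injectivity of $X_g$ on the surfaces considered here is proved in \cite{MST}. In dimensions three and higher, conjugate points are not an obstruction by themselves: under a convex foliation condition, which allows them, both the linear problem \cite{UV} and the conformal non-linear one \cite{SUV} are stable.

The paper is organized as follows. Section~\ref{sec2} contains a normal form for the geodesics near a pair of conjugate points. Section~\ref{sec3} collects estimates in Gevrey classes. In Section~\ref{sec4}, we analyze the lens data of oscillating conformal factors. The main results are stated and proved in Section~\ref{sec5}.

\section{The lens data and the geometry near conjugate points}\label{sec2}

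\subsection{The lens data and their variation}
Under our assumptions, $M$ is a disk with global isothermal coordinates \cite[Chapter~3]{PSU}. So we take $M$ to be the closed unit disk and $g$ to be $e^{2\sigma}$ times the Euclidean metric. The norms in \eqref{1.1} and the notion of real analyticity refer to these coordinates. Non-trapping together with strict convexity is an open condition in $C^2$. We only compare metrics which agree at the points of $\bo$. Their lens data are then smooth functions on the same manifold $\partial_+SM$ of inward pointing unit vectors.

Let $\pi:SM\to M$ be the unit circle bundle of $g$. Let $G$ be the generator of the geodesic flow and $V$ that of the rotation in the fibers. The fields $G$, $V$, $[G,V]$ form a frame. We write $v^\perp$ for $v$ rotated by $90$ degrees, and $\alpha$ for the canonical one-form restricted to $\partial SM$.

Let $h^\vt$ be a smooth family of functions, small in $C^2$ and supported in a fixed compact subset of the interior of $M$. Set $g^\vt=e^{2h^\vt}g$, and let $(L^\vt,\ell^\vt)$ be its lens data. We parameterize the geodesics of $g^\vt$ by their $g$-length $t$. They are then the projections of the integral curves on $SM$ of
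\begin{equation}\label{2.1}
G+qV,\qquad q(x,v)=\d h^\vt(v^\perp).
\end{equation}
Consider the X-ray transform of the variation,
\begin{equation}\label{2.2}
F^\vt(\zeta)=X_{g^\vt}(\partial_\vt h^\vt)(\zeta)=\int(\partial_\vt h^\vt)\,e^{h^\vt}\,\d t,
\end{equation}
where the integral is taken over the $g^\vt$-geodesic issued from $\zeta$. If we view $L$, $\ell$, $F$ as functions of $(\zeta,\vt)$, the first variation formula for the length reads
\[
\d\ell=L^*\alpha-\alpha+F\,\d\vt .
\]
Its exterior derivative shows that $L^\vt$ preserves $\d\alpha$, and that $\d\alpha(\partial_\vt L,\d_\zeta L\,\cdot)=\d_\zeta F$. Since $\d\alpha$ is symplectic in the interior of $\partial_+SM$, we get there
\begin{equation}\label{2.3}
\partial_\vt\ell^\vt=F^\vt+\alpha(\partial_\vt L^\vt),\qquad
\partial_\vt L^\vt=\d L^\vt(\Xi^\vt),\quad\text{where } \d\alpha(\Xi^\vt,\cdot)=\d F^\vt .
\end{equation}

\subsection{A normal form}
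We first pass to a convenient pair of conjugate points.

\begin{lemma}\label{lem_red}
If $g$ is not simple, then there is $f\in C_0^\infty(M^{\rm int})$, arbitrarily small in $C^\infty$, so that $e^{2f}g$ has the following property.

\textup{(A)} There is a maximal geodesic $\gamma_0$ and interior points $p_\nu=\gamma_0(t_\nu)$, $\nu=1,2$, $t_1<t_2$, conjugate along it. The geodesic $\gamma_0$ passes through each $p_\nu$ only once, and the metric is real analytic near $\gamma_0([t_1,t_2])$.
\end{lemma}

\begin{proof}
Some maximal geodesic $\gamma:[0,\ell]\to M$ has conjugate points. By the Sturm separation theorem, the scalar Jacobi field vanishing at $0$ has a zero in $(0,\ell]$. Suppose that the first one is $\ell$. Take $f=-\eps\chi n^2$, where $\chi\ge0$ is a cutoff near an interior point of $\gamma$ which is not a self-intersection, and $n$ is the signed distance to $\gamma$ there. Then $\gamma$ remains a geodesic, and the curvature along it increases by $2\eps\chi$. By the Sturm comparison theorem, the first zero moves to $(0,\ell)$.

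Thus we may assume that for small $t_1>0$, the next conjugate time $t_2$ is less than $\ell$. Zeros of Jacobi fields are simple, so this property is stable under small perturbations of the metric. Replace $\sigma$ by $\sigma+\chi(P-\sigma)$, where $P$ is a polynomial close to $\sigma$ and the cutoff $\chi$ equals $1$ on a large interior disk. Finally, the self-intersections of the geodesic are transversal, hence finite in number, and $t_1\mapsto t_2$ is strictly increasing. We can therefore avoid them by moving $t_1$.
\end{proof}

From now until Theorem~\ref{thm_loop} has been proved, we assume that $g$ satisfies (A). Set $v_\nu=\dot\gamma_0(t_\nu)\in SM$.

\begin{lemma}\label{lem_nf}
There are coordinates $z=(\Phi,y)$ on the space of the directed geodesics near $\gamma_0$, vanishing at $\gamma_0$, with the following properties for $\nu=1,2$. Near $v_\nu$ there is a function $s$ with $s(v_\nu)=0$ and $Gs>0$, so that $(z,s)$ are analytic coordinates on $SM$. In a neighborhood $U_\nu$ of $p_\nu$, there are analytic coordinates $x=(x_1,x_2)$ in which $\pi$ is given by
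\begin{equation}\label{2.4}
\pi_\nu(z,s)=\left(\Phi-s^2,\ y+s\kappa_\nu(z,s)\right),\qquad\kappa_\nu(0,0)\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Choose analytic coordinates $(\Phi_0,y)$ on an analytic surface transversal to $G$ at $v_1$, centered at $v_1$, and extend them as constants along the flow. By (A), they are analytic near $v_2$, too. Since $p_1$ and $p_2$ are conjugate, the flow takes $V(v_1)$ to a non-zero multiple of $V(v_2)$. After a linear change of $(\Phi_0,y)$, we therefore have $V\Phi_0=0$ and $Vy\ne0$ at both $v_1$ and $v_2$. Set $\Phi=\Phi_0+Ay^2$ with $A$ large. Then $V\Phi=0$ and $V^2\Phi>0$ at both points.

Apply the Morse lemma with parameters in the fibers of $SM$. Near $v_\nu$ we get $\Phi=\varphi\circ\pi+s^2$, with $\varphi$ and $s$ analytic, $s(v_\nu)=0$ and $Vs\ne0$. At $v_\nu$, we have $G\Phi=V\Phi=0$ and $\d\Phi\neq0$. Therefore,
\[
2\,(Gs)(Vs)=GV\Phi=[G,V]\Phi\ne0\quad\text{at }v_\nu .
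\]
Choose the sign of $s$ so that $Gs>0$. The surface $\{s=0\}$ is transversal to both $G$ and $V$. Hence $(z,s)$ are coordinates, and $\pi$ maps $\{s=0\}$ diffeomorphically onto a neighborhood of $p_\nu$. Let $x$ be the coordinates there obtained from $z$ through this map. Then $x_1=\varphi$, which gives \eqref{2.4}. Finally, $\kappa_\nu(0,0)\ne0$ because $\pi_*G\ne0$.
\end{proof}

We keep the notation $\varphi=x_1$ in both $U_1$ and $U_2$. By \eqref{2.4}, \textit{the geodesic tangent to the level set of $\varphi$ at the point $x$ is the one with $z=x$}, up to orientation, and this holds near $p_1$ and near $p_2$ alike. We take $U_1$, $U_2$ disjoint and so small that the geodesics close to $\gamma_0$ meet them only inside the charts $(z,s)$.

\section{Gevrey norms and averaging}\label{sec3}

For a smooth function $f$ on $\R^n$ and $\rho>0$, set
\[
\|f\|_\rho=\sum_{\beta}\frac{\rho^{|\beta|}}{\beta!\,|\beta|!}\sup|\partial^\beta f| ,
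\]
and let $\|f\|'_\rho$ be the same sum without the term $\beta=0$. For vector valued $f$, we take the maximum over the components. Some variables may lie in $\T=\R/2\pi\mathbf Z$. If $f$ depends on a parameter $s$ in which we do not differentiate, the suprema are taken over $s$ as well. Norms of this kind are standard, see, e.g., \cite{BF}. The constants in this section depend only on $n$.

\begin{lemma}\label{lem_gev}\

\textup{(a)} $\|f_1f_2\|_\rho\le\|f_1\|_\rho\|f_2\|_\rho$.

\textup{(b)} If $\|\Psi\|'_\rho\le\rho'$, then $\|f\circ\Psi\|_\rho\le\|f\|_{\rho'}$. For $\Psi=\Id+u$, one can take $\rho'=\rho+\|u\|'_\rho$.

\textup{(c)} $\|\partial_if\|_{\rho-\eta}\le C\rho\eta^{-2}\|f\|_\rho$ for $0<\eta<\rho$.

\textup{(d)} Let $\rho\le d/C$. For two concentric cubes whose sides differ by at least $d$, there is a cutoff $0\le\chi\le1$, equal to $1$ on the smaller one and supported in the larger one, with $\|\chi\|_\rho\le C$. If $f$ is holomorphic and $|f|\le A$ in the complex $d$-neighborhood of a set, then $\|f\|_\rho\le CA$ and $\|f\|'_\rho\le CA\rho/d$, with the suprema taken over that set.
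\end{lemma}

\begin{proof}
Part (a) is the Leibniz formula combined with $l_1!\,l_2!\le(l_1+l_2)!$. For (b), substitute the Taylor series of $\Psi$, without its constant term, into that of $f$. Each resulting term is a Taylor coefficient of $f$ of some order $j$ times $j$ coefficients of $\Psi$ of orders $l_1,\dots,l_j\ge1$. Now use $j!\,l_1!\cdots l_j!\le(l_1+\dots+l_j)!$ and sum. Part (c) follows from $(l+1)^2(1-\eta/\rho)^l\le C(\rho/\eta)^2$. For (d), rescale a fixed cutoff of Gevrey class $2$, and use the Cauchy inequalities.
\end{proof}

The proofs of (a) and (b) are pointwise, so they also apply when $f_1$, $f_2$ or $\Psi$ are considered on a subset only.

\begin{lemma}\label{lem_flow}
Let $f(s,w)$ be a vector field in $w$, piecewise smooth in $s$, where $s$ varies in an interval of length at most $1$. Assume that $\|f\|_\rho\le\eta<\rho$ and $\sum_i\|\partial_{w_i}f\|_\rho\le1/2$. Then the solution of $\partial_sW=f(s,W)$ with initial value $w$ is $W=w+u(s,w)$, where $\|u\|_{\rho-\eta}\le\|f\|_\rho$. If $\tilde f$ is another such field, then $\|u-\tilde u\|_{\rho-\eta}\le2\|f-\tilde f\|_\rho$.
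\end{lemma}

\begin{proof}
By Lemma~\ref{lem_gev}(b), the map $u\mapsto\int^sf(s',w+u(s',w))\,\d s'$ preserves the ball $\|u\|_{\rho-\eta}\le\|f\|_\rho$. By the mean value formula and Lemma~\ref{lem_gev}(a), (b), it is a contraction with constant $1/2$ on the ball $\|u\|_{\rho-\eta}\le\eta$. Both claims follow.
\end{proof}

The next lemma says that a fast phase is forgotten once the perturbation has been crossed. The proof trades a shift of the phase for a shift of the time and then uses periodicity. This device is familiar from the theory of exponentially small splitting of separatrices \cite{GL}.

\begin{lemma}\label{lem_av}
Let $f(\tau,w,\psi)$, $\psi\in\T$, vanish for $\tau$ outside an interval of length $1/2$. Assume that $\rho\le1$, $\lambda\rho\ge C$, and $\|f\|_\rho\le\rho/C$, the norm being taken in all variables. Let $S^\vt(w)$ be the value at $\tau=+\infty$ of the solution of
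\[
\partial_\tau W=f(\tau,W,\lambda\tau+\vt),\qquad W(-\infty)=w .
\]
Then $|S^\vt(w)-S^0(w)|\le C\exp(-\sqrt{\lambda\rho}/C)$ for all $\vt$ and $w$.
\end{lemma}

\begin{proof}
The substitution $\tau'=\tau+\vt/\lambda$ turns the equation into
\[
\partial_{\tau'}W=f(\tau'-\xi,W,\lambda\tau'),\qquad\xi=\vt/\lambda .
\]
Regard $\xi$ as one more component of $W$, with zero derivative. For $|\xi|\le1/4$, the right-hand side vanishes outside a fixed $\tau'$ interval of length $1$. By Lemma~\ref{lem_gev}(c), we can apply Lemma~\ref{lem_flow} on that interval with $(\rho/2,\rho/4)$ in place of $(\rho,\eta)$. It gives
\[
|\partial_\vt^lS^\vt(w)|\le l!^2\left(\frac4{\lambda\rho}\right)^l\le\left(\frac{4l^2}{\lambda\rho}\right)^l,\qquad l\ge1,\quad|\vt|\le\lambda/4 .
\]
On the other hand, $S^\vt$ is $2\pi$-periodic in $\vt$. By Parseval's identity, it differs from its mean by at most $C\sup|\partial^l_\vt S^\vt|$, with $C$ independent of $l\ge1$. Take $l$ to be the integer part of $\sqrt{\lambda\rho}/4$.
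\end{proof}

\section{Oscillating conformal factors}\label{sec4}

We study conformal factors of the form
\begin{equation}\label{4.1}
h^\vt(x)=H_\nu(x,\lambda\varphi(x)+\vt)\ \text{ in }U_\nu,\qquad h^\vt=0\ \text{ outside }U_1\cup U_2,
\end{equation}
where $H_\nu(x,\psi)$ is $2\pi$-periodic in $\psi$.

\subsection{Heuristic arguments}
This subsection is not used in the proofs. A geodesic crossing the level sets of $\varphi$ transversally averages the oscillations. It is deflected, but by an amount which hardly depends on $\vt$. A geodesic tangent to a level set is in resonance with them. By \eqref{2.4}, the phase along it is $\lambda\Phi+\vt-\lambda s^2$, near $p_1$ and near $p_2$. All non-linear interactions therefore produce harmonics of the single phase $\omega=\lambda\Phi+\vt$, and the data should look like $\sum_jA_j(z)e^{\mathrm ij\omega}$ with slowly varying $A_j$. For $j\neq0$, the stationary phase formula shows that $A_j(z)$ can be adjusted by changing the $j$-th Fourier coefficient of $H_2$ at $x=z$. We cannot do this for $A_0$, and we do not need to.

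To get an exponential bound, the adjustment has to be repeated about $N$ times, with $N$ a power of $\lambda$. Each step may then reduce the Gevrey radius $\rho$ by a factor of $1-O(1/N)$ only. This is why we let the supports shrink: for $s$ small, the map $z\mapsto\pi_\nu(z,s)$ is close to the identity.

\subsection{Non-resonant geodesics}
Let $N$ be a large integer, and set
\begin{equation}\label{4.2}
\lambda=N^{40},\quad r=N^{-2},\quad d=N^{-3},\quad\rho_*=N^{-4},\quad\eta=N^{-5}.
\end{equation}
Below, $C$ and $c$ are positive constants independent of $N$, and all statements are made for $N$ large enough. Let $Q(R)=[-R,R]^2$, in the variable $x$ or $z$.

We call $H=(H_1,H_2)$ \textit{admissible} if the $H_\nu$ are real functions on $\R^2\times\T$, supported in $Q(2r)\times\T$, and $\|H\|_{\rho_*}\le\lambda^{-10}$. Since $\lambda/\rho_*\le\lambda^2$, we have
\begin{equation}\label{4.3}
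\|h^\vt\|_{C^l}\le C_l\lambda^{2l}\|H\|_{\rho_*},
\end{equation}
and the derivatives in $\vt$ obey the same bound. In particular, for admissible $H$, the metrics $g^\vt$ are non-trapping and $O(\lambda^{-4})$ close to $g$ in $C^3$. By Gronwall's inequality, the integral curves of \eqref{2.1} stay $O(\lambda^{-8})$ close to those of $G$ with the same initial data. In $U_\nu$,
\begin{equation}\label{4.4}
q=b\cdot\partial_xH_\nu+\lambda b_1\partial_\psi H_\nu,\qquad b=(\d x_1(v^\perp),\d x_2(v^\perp)).
\end{equation}

\begin{proposition}\label{pr_nr}
Let $H$ be admissible and supported in $Q(R)\times\T$, $R\le2r$. Let $\Gamma$ be the $g$-geodesic issued from $\zeta\in\partial_+SM$. Assume that neither $\Gamma$ nor its reversal is one of the geodesics near $\gamma_0$ with $z\in Q(R+d/2)$. Then
\[
|L^\vt(\zeta)-L^0(\zeta)|+|F^\vt(\zeta)-F^0(\zeta)|\le e^{-N^4}\qquad\text{for all }\vt .
\]
\end{proposition}

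\begin{proof}
We claim that $|G\varphi|\ge cd$ at every point of $\Gamma$ lying over some $x\in Q(R+d/4)\subset U_\nu$. Otherwise, $\dot\Gamma$ or $-\dot\Gamma$ would be within $Ccd$ of the vector $(z,s)=(x,0)$, which is tangent to the level set of $\varphi$. For small $c$, it would then have $z\in Q(R+d/2)$, contrary to the assumption.

By a \textit{passage} we mean a maximal arc of $\Gamma$ contained in $Q(R+d/4)\subset U_\nu$ which meets $Q(R+d/8)$. Its length is between $cd$ and $Cr$, so there are $O(N^3)$ passages. The $g^\vt$-geodesics issued from $\zeta$ can meet the support of $h^\vt$ only near the passages.

Fix a passage. It lies in one of finitely many analytic flow boxes covering $S_{p_\nu}M$, with coordinates $(z',t)$ in which $G=\partial_t$. Let $z'_0$ be the value of $z'$ on $\Gamma$, and let $J$ be the range of $\varphi$ on the passage. We replace $t$ by $\tau=\varphi$. By the inverse function theorem, $t$ is a holomorphic function of $(z',\tau)$ in a complex $cd^2$-neighborhood of $\{z_0'\}\times J$, and $|G\varphi|\ge cd$ there, with a smaller $c$. Since $V\varphi=0$, \eqref{2.1} and \eqref{2.2} take the form
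\[
\frac{\d z'}{\d\tau}=\frac{q\,Vz'}{G\varphi},\qquad\frac{\d F}{\d\tau}=\frac{e^{H_\nu}\partial_\psi H_\nu}{G\varphi}.
\]
Here $H_\nu$ and its derivatives are evaluated at $(x(z',\tau),\lambda\tau+\vt)$. The right-hand sides vanish for $\tau$ near the ends of $J$. Multiply them by a cutoff in $z'$ on the scale $cd^2$, equal to $1$ near $z_0'$, and extend them by zero. This does not affect the trajectories we consider, because $\lambda^{-8}\ll d^2$.

We obtain a field $f(\tau,w,\psi)$, $w=(z',F)$, of the type in Lemma~\ref{lem_av}. If $\tau$ decreases along $\Gamma$, we first change the signs of $\tau$, $\psi$ and $\vt$. Take $\rho=N^{-11}$. By Lemma~\ref{lem_gev}(d), $\|x\|'_\rho\le C\rho/d^2\le\rho_*/2$. Then \eqref{4.4} and Lemma~\ref{lem_gev}(a)--(c) give $\|f\|_\rho\le CN^7\lambda^{-9}$. By Lemma~\ref{lem_av}, if the value of $w$ at the beginning of the passage is kept fixed, then its value at the end varies with $\vt$ by $O(e^{-cN^{14}})$.

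The value at the end is a uniformly Lipschitz function of the initial one. The same is true for the changes of coordinates between consecutive passages, and for the map giving the exit vector. The total variation with $\vt$ is therefore at most $C^{N^3}e^{-cN^{14}}\le e^{-N^4}$.
\end{proof}

\subsection{Resonant geodesics}
We turn to the geodesics with $z\in Q(5r)$. Since $\kappa_\nu(0,0)\neq0$, there is $C_0$ so that in the charts of Lemma~\ref{lem_nf},
\begin{equation}\label{4.5}
z\in Q(6r),\quad\pi_\nu(z,s)\in Q(3r)\quad\Longrightarrow\quad|s|<C_0r/2 .
\end{equation}
We use $s$ as the time and add the variable $\omega=\lambda\Phi+\vt\in\T$. Set $w=(z,\omega)$ and $a_\nu=1/Gs$. By \eqref{2.4}, the argument of $H_\nu$ in \eqref{4.1} is
\[
\Pi_\nu(s,w)=(\pi_\nu(z,s),\ \omega-\lambda s^2).
\]
Equations \eqref{2.1} and \eqref{2.2} become
\begin{equation}\label{4.6}
\frac{\d z}{\d s}=\frac{a_\nu q\,Vz}{1+a_\nu q\,Vs},\qquad\frac{\d\omega}{\d s}=\lambda\frac{\d\Phi}{\d s},\qquad
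\frac{\d F}{\d s}=\frac{a_\nu e^{H_\nu}\partial_\psi H_\nu}{1+a_\nu q\,Vs}=:P[H],
\end{equation}
where $q$ is given by \eqref{4.4}, and $H_\nu$ and its derivatives are evaluated at $\Pi_\nu(s,w)$. The parameter $\vt$ has disappeared from this system.

The coefficients $a_\nu$, $1/a_\nu$, $b$, $\kappa_\nu$, $Vz$, $Vs$ are analytic functions of $(z,s)$ near $0$. We extend them to $\R^3$ by a fixed cutoff as in Lemma~\ref{lem_gev}(d). Then they have finite norms for some fixed radius, and \eqref{4.6} is defined for all $w$. Solve it over $|s|\le C_0r$ with $\nu=1$, starting from $w$ and $F=0$, and then over the same interval with $\nu=2$. Let $\mathcal F[H](w)$ be the final value of $F$. The coordinates $z$ are constant between $U_1$ and $U_2$. So by \eqref{4.5}, for admissible $H$,
\begin{equation}\label{4.7}
F^\vt(\zeta)=\mathcal F[H](z,\lambda\Phi+\vt)\qquad\text{if }z=z(\zeta)\in Q(5r).
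\end{equation}
The linear part of $\mathcal F$ is
\[
\mathcal RH(w)=\sum_{\nu=1,2}\int_{|s|\le C_0r}P_0[H]\,\d s,\qquad P_0[H]=a_\nu\,(\partial_\psi H_\nu)\circ\Pi_\nu .
\]
It has zero mean in $\omega$.

In the next two lemmas, $\rho_*\le\rho\le3\rho_*$, and we use two facts repeatedly. First, by Lemma~\ref{lem_gev}(c), a derivative costs a factor $CN^6$ if we give up a fixed fraction of $\eta$ in the radius. Second, for $|s|\le C_0r$, the only component of $\Pi_\nu(s,w)-w$ depending on $w$ is $s\kappa_\nu$, and
\begin{equation}\label{4.8}
\|s\kappa_\nu\|'_\rho\le Cr\rho\le C\eta/N .
\end{equation}
Hence composition with $\Pi_\nu$ costs only $o(\eta)$ in the radius.

\begin{lemma}\label{lem_nl}
Let $\|H\|_\rho,\|\tilde H\|_\rho\le\eps_1\le\lambda^{-10}$. Then $\|\mathcal RH\|_{\rho-\eta/2}\le\lambda\|H\|_\rho$, and
\[
\|\mathcal F[H]-\mathcal F[\tilde H]-\mathcal R(H-\tilde H)\|_{\rho-\eta/2}\le\lambda^3\eps_1\|H-\tilde H\|_\rho .
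\]
\end{lemma}

\begin{proof}
Each estimate below holds after reducing the radius by $\eta/20$ a few times, by less than $\eta/2$ in total, and we omit the radii. Put $\Delta=\|H-\tilde H\|_\rho$. The bound for $\mathcal R$ follows from $\|P_0[H]\|\le CN^6\|H\|_\rho$.

By \eqref{4.4} and \eqref{4.8}, $\|q\|\le CN^6\lambda\eps_1$, so the denominators in \eqref{4.6} can be expanded in geometric series. Let $f$ and $\tilde f$ be the right-hand sides of the equations for $w$, corresponding to $H$ and $\tilde H$. Then
\[
\|f\|\le CN^6\lambda^2\eps_1,\qquad\|\partial_wf\|\le CN^{12}\lambda^2\eps_1,\qquad\|f-\tilde f\|\le CN^6\lambda^2\Delta ,
\]
and $\tilde f$ satisfies the first two bounds as well. Apply Lemma~\ref{lem_flow} on the two $s$ intervals put one after the other. The solutions are $w+u$ and $w+\tilde u$, with
\[
\|u\|+\|\tilde u\|\le CN^6\lambda^2\eps_1,\qquad\|u-\tilde u\|\le CN^6\lambda^2\Delta .
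\]
Since $P-P_0$ is at least quadratic in $H$, we also have
\begin{gather*}
\|P[H]-P[\tilde H]-P_0[H-\tilde H]\|\le CN^{12}\lambda\eps_1\Delta,\\
\|\partial_wP[H]\|\le CN^{12}\eps_1,\qquad\|\partial_wP_0[H-\tilde H]\|\le CN^{12}\Delta .
\end{gather*}
The function to be estimated is the integral in $s$ of
\begin{align*}
&\big(P[H](w+u)-P[H](w+\tilde u)\big)+\big(P[H]-P[\tilde H]-P_0[H-\tilde H]\big)(w+\tilde u)\\
&\quad+\big(P_0[H-\tilde H](w+\tilde u)-P_0[H-\tilde H](w)\big).
\end{align*}
By the mean value formula, each of the three terms has norm at most $CN^{18}\lambda^2\eps_1\Delta$. It remains to note that $CN^{18}\le\lambda$.
\end{proof}

We now invert $\mathcal R$ approximately, using the second conjugate point only. Fix a cutoff $\chi_*(z)$, equal to $1$ on $Q(4r)$ and supported in $Q(5r)$, with $\|\chi_*\|_{3\rho_*}\le C$. For $E=\sum_{j\ne0}E_j(z)e^{\mathrm ij\omega}$, define
\[
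BE(x,\psi)=\frac1{a_2(x,0)}\sum_{j\ne0}\frac1{\mathrm ij}\left(\frac{|j|\lambda}\pi\right)^{1/2}e^{\mathrm i\pi\sgn(j)/4}E_j(x)e^{\mathrm ij\psi}.
\]
The operator $B$ maps real functions to real ones and does not enlarge the support in the first variable.

\begin{lemma}\label{lem_inv}
Let $E$ be supported in $Q(2r)\times\T$ and have zero mean in $\omega$. Then
\[
\|BE\|_{\rho-\eta/4}\le\lambda\|E\|_\rho,\qquad\|\chi_*\mathcal R(0,BE)-E\|_{\rho-\eta/2}\le CN^{-2}\|E\|_\rho .
\]
\end{lemma}

\begin{proof}
The projection onto a Fourier mode is an average of translations in $\omega$ with unimodular weights. Therefore,
\begin{equation}\label{4.9}
\|E_je^{\mathrm ij\omega}\|_{\rho-\eta/4}\le|j|^{-1}\|\partial_\omega E\|_{\rho-\eta/4}\le CN^6|j|^{-1}\|E\|_\rho .
\end{equation}
Summing over $j$ gives the first estimate, with the constant $CN^6\lambda^{1/2}\le\lambda$. Next,
\[
\chi_*\mathcal R(0,BE)=\sum_{j\ne0}\left(\frac{|j|\lambda}\pi\right)^{1/2}e^{\mathrm i\pi\sgn(j)/4}\int_{|s|\le C_0r}A_j(s,w)e^{-\mathrm ij\lambda s^2}\d s,
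\]
where
\[
A_j(s,w)=\chi_*(z)\,a_2(z,s)\,\frac{E_j}{a_2(\cdot,0)}\big(\pi_2(z,s)\big)\,e^{\mathrm ij\omega}.
\]
We have $A_j(0,w)=E_j(z)e^{\mathrm ij\omega}$. By \eqref{4.5}, $A_j$ vanishes near $s=\pm C_0r$. By \eqref{4.8} and \eqref{4.9},
\[
\|\partial_s^lA_j\|_{\rho-\eta/2}\le CN^{18}|j|^{-1}\|E\|_\rho,\qquad l\le2 .
\]
For $A\in C_0^2(-1,1)$ and real $\tau$ with $|\tau|\ge1$,
\[
\Big|\int A(s)e^{-\mathrm i\tau s^2}\d s-\Big(\frac\pi{|\tau|}\Big)^{1/2}e^{-\mathrm i\pi\sgn(\tau)/4}A(0)\Big|\le\frac C{|\tau|}\|A\|_{C^2}.
\]
To see this, write $A=A(0)\chi+sA_1$ with a fixed cutoff $\chi$ and integrate by parts once. Apply this inequality to all $w$ derivatives of $A_j$, with $\tau=j\lambda$. The main terms add up to $E$. The errors add up to at most
\[
CN^{18}\lambda^{-1/2}\sum_{j\neq0}|j|^{-3/2}\,\|E\|_\rho\le CN^{-2}\|E\|_\rho. \qedhere
\]
\end{proof}

\section{Non-linear cancellation and instability}\label{sec5}

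\subsection{Loops of metrics with almost the same lens data}
Fix $K\ge14$. Let $\chi(x)$ be a cutoff equal to $1$ on $Q(r/2)$ and supported in $Q(r)$, with $\|\chi\|_{3\rho_*}\le C$. At the first conjugate point, we put
\begin{equation}\label{5.1}
H_1(x,\psi)=\eps\chi(x)\cos\psi,\qquad\eps=\lambda^{-K}.
\end{equation}
For a function $f(z,\omega)$, let $f^\sharp$ be $f$ minus its mean in $\omega$. The next proposition removes the oscillating part of $\mathcal F$.

\begin{proposition}\label{pr_it}
There is $H_2$ so that $H=(H_1,H_2)$ is admissible, $\|H\|_{\rho_*}\le\lambda^4\eps$, and
\[
\|\chi_*\mathcal F[H]^\sharp\|_{\rho_*}\le2^{-N}\lambda^2\eps .
\]
\end{proposition}

\begin{proof}
For $0\le i\le N$, set $r_i=r+id$ and $\rho_i=2\rho_*-i\eta$. Then $r_N=2r$ and $\rho_N=\rho_*$. Let $\chi_i(z)$ be a cutoff equal to $1$ on $Q(r_i+d/2)$ and supported in $Q(r_{i+1})$, with $\|\chi_i\|_{3\rho_*}\le C$. Starting from $H_2^0=0$, define
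\[
E^i=\chi_*\mathcal F[H_1,H_2^i]^\sharp,\qquad D^i=-B(\chi_iE^i),\qquad H_2^{i+1}=H_2^i+D^i .
\]
Then $H^i_2$ is real and supported in $Q(r_i)\times\T$. We prove by induction that
\begin{equation}\label{5.2}
\|E^i\|_{\rho_i}\le2^{-i}\lambda^2\eps .
\end{equation}
For $i=0$, this is Lemma~\ref{lem_nl} with $\rho=3\rho_*$ and $\tilde H=0$. Assume that \eqref{5.2} holds up to some $i<N$. By Lemma~\ref{lem_inv},
\[
\|D^l\|_{\rho_l-\eta/4}\le C\lambda\|E^l\|_{\rho_l}\le C2^{-l}\lambda^3\eps,\qquad l\le i .
\]
Hence $(H_1,H_2^i)$ and $(H_1,H_2^{i+1})$ have norms at most $\lambda^4\eps\le\lambda^{-10}$ at the radius $\rho_i-\eta/4$. In particular, they are admissible. Write
\begin{equation}\label{5.3}
\begin{split}
E^{i+1}={}&(1-\chi_i)E^i+\big(\chi_iE^i-\chi_*\mathcal R(0,B(\chi_iE^i))\big)\\
&+\chi_*\big(\mathcal F[H_1,H_2^{i+1}]-\mathcal F[H_1,H_2^i]-\mathcal R(0,D^i)\big)^\sharp .
\end{split}
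\end{equation}
By Lemmas \ref{lem_inv} and \ref{lem_nl}, the last two terms have total norm at most
\begin{equation}\label{5.4}
C(N^{-2}+\lambda^8\eps)\|E^i\|_{\rho_i}\le\tfrac14\|E^i\|_{\rho_i}
\end{equation}
at the radius $\rho_{i+1}$.

The first term, $f=(1-\chi_i)E^i$, involves non-resonant geodesics only. By \eqref{4.7} and Proposition~\ref{pr_nr} with $R=r_i$, we have $\sup|f|\le2e^{-N^4}$. Also, $\|f\|_{\rho_i}\le1$, and $f$ is supported in a fixed compact subset of $\R^2\times\T$. We interpolate between those two bounds. Use the Sobolev embedding $H^2\subset L^\infty$ in three variables and the inequality $\|\partial^\beta f\|_{L^2}^2\le\|f\|_{L^2}\|\partial^{2\beta}f\|_{L^2}$. For $l=|\beta|\le N^3$, they give
\[
\sup|\partial^\beta f|^2\le Ce^{-N^4}(2l+4)!^2\rho_*^{-2l-4}\le e^{-N^4/2}.
\]
The terms with $|\beta|>N^3$ contribute to $\|f\|_{\rho_{i+1}}$ at most
\[
(1-\eta/\rho_i)^{N^3}\|f\|_{\rho_i}\le e^{-N^2/2}.
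\]
Therefore, $\|f\|_{\rho_{i+1}}\le2e^{-N^2/2}\le2^{-N-2}\lambda^2\eps$. Together with \eqref{5.3} and \eqref{5.4}, this proves \eqref{5.2} for $i+1$. Take $H_2=H_2^N$.
\end{proof}

We can now state the non-linear counterpart of the cancellation of singularities in \cite{MSU}.

\begin{theorem}\label{thm_loop}
Let $g$ satisfy \textup{(A)}, and fix $K\ge14$ and $m\ge0$. For $N$ large and $\lambda=N^{40}$, let $g^\vt=e^{2h^\vt}g$ be defined by \eqref{4.1}, with $H$ as in Proposition~\ref{pr_it}. Then

\textup{(a)} $h^\vt$ is supported within $O(N^{-2})$ of $\{p_1,p_2\}$, and $\|h^\vt\|_{C^l}\le C_l\lambda^{2l+4-K}$ for every $l$;

\textup{(b)} $\delta_m(g^0,g^\vt)\le e^{-N/8}$ for all $\vt$;

\textup{(c)} $\dist(g^0,g^\pi)\ge\lambda^{-K-2}$.
\end{theorem}

\begin{proof}
Part (a) follows from \eqref{4.3}. To prove (b), we show first that
\begin{equation}\label{5.5}
|L^\vt(\zeta)-L^0(\zeta)|+|F^\vt(\zeta)-F^0(\zeta)|\le C2^{-N}
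\end{equation}
for all $\zeta$ and $\vt$. Only the geodesics meeting a fixed interior compact set matter. They are uniformly transversal to $\bo$, and on them, $L^\vt\to L_g$ and $F^\vt\to0$ in $C^1$ as $N\to\infty$, uniformly in $\vt$.

Let $z(\zeta)\in Q(4r)$. By \eqref{4.7} and Proposition~\ref{pr_it}, $F^\vt$ is there the sum of a function independent of $\vt$ and a function which is $O(2^{-N})$ together with its first derivatives in $\zeta$. This gives \eqref{5.5} for $F$. It also gives $\Xi^\vt=\bar\Xi+O(2^{-N})$ in \eqref{2.3}, with $\bar\Xi$ independent of $\vt$. Since $L^\vt$ is periodic in $\vt$,
\[
0=\int_0^{2\pi}\partial_\vt L^\vt(\zeta)\,\d\vt=\Big(\int_0^{2\pi}\d L^\vt(\zeta)\,\d\vt\Big)\bar\Xi+O(2^{-N}).
\]
The matrix in the parentheses is close to $2\pi\,\d L_g(\zeta)$, which is injective. Therefore $\bar\Xi=O(2^{-N})$. Then $\partial_\vt L^\vt(\zeta)=O(2^{-N})$ by \eqref{2.3}, and \eqref{5.5} follows.

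Assume next that the reversal of the $g$-geodesic issued from $\zeta$ has $z\in Q(3r)$. Then $\zeta'=-L^0(\zeta)$ has $z(\zeta')\in Q(4r)$, and $L^0(\zeta')=-\zeta$. By the previous case, $\zeta'':=-L^\vt(\zeta')=\zeta+O(2^{-N})$. By reversibility,
\[
L^\vt(\zeta'')=-\zeta'=L^0(\zeta),\qquad F^\vt(\zeta'')=F^\vt(\zeta')=F^0(\zeta)+O(2^{-N}).
\]
Since $L^\vt$ and $F^\vt$ are uniformly Lipschitz, \eqref{5.5} holds again. For all remaining $\zeta$, it follows from Proposition~\ref{pr_nr} with $R=2r$.

By \eqref{4.3}, the field \eqref{2.1} is bounded in $C^1$, and each of its higher derivatives, including those in $\vt$, is bounded by a power of $\lambda$. By the variational equations, each derivative of $L^\vt(\zeta)$ and $\ell^\vt(\zeta)$ in $(\zeta,\vt)$ is bounded by a power of $\lambda$, too. Interpolating with \eqref{5.5}, we see that each derivative of $L^\vt-L^0$ is $O(\lambda^C2^{-N/2})$, with $C$ depending on its order. The first identity in \eqref{2.3} now gives
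\[
\partial_\vt\ell^\vt=F^0+O(\lambda^C2^{-N/2}).
\]
The left-hand side has zero mean in $\vt$. So $F^0$, and then $\ell^\vt-\ell^0$, are $O(\lambda^C2^{-N/2})$. One more interpolation yields $\delta_m(g^0,g^\vt)=O(\lambda^C2^{-N/4})$, which implies (b).

For (c), let $\Theta$ fix $\bo$, and let $\delta=\|\Theta^*g^\pi-g^0\|_{C^0}$. We may assume that $\delta$ is small. Both metrics are conformal to the Euclidean one, with uniformly bounded factors. Hence $\d\Theta$ is bounded, and the ratio of its singular values is $1+O(\delta)$. Identify $M$ with the unit disk in $\mathbf C$. Since $\Theta$ preserves the orientation, we get $|\bar\partial\Theta|\le C\delta$. The function $\Theta-\Id$ vanishes on $\bo$, so
\[
\|\Theta-\Id\|_{L^2}\le C\|\nabla(\Theta-\Id)\|_{L^2}=2C\|\bar\partial\Theta\|_{L^2}\le C'\delta .
\]
Let $u=\chi\cos(\lambda\varphi)$ in $U_1$, extended by zero. Its Lipschitz constant is $O(\lambda)$. Therefore,
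\[
\int u\,\d\Vol_{g^\pi}=\int u\circ\Theta\,\d\Vol_{\Theta^*g^\pi}=\int u\,\d\Vol_{g^0}+O(\lambda\delta).
\]
On the other hand, $h^0=-h^\pi=\eps u$ in $U_1$ by \eqref{5.1}, and $\lambda r\gg1$. This gives
\[
\int u\,(\d\Vol_{g^0}-\d\Vol_{g^\pi})=2\int u\sinh(2\eps u)\,\d\Vol_g\ge c\eps r^2 .
\]
We conclude that $\delta\ge c\eps r^2/\lambda\ge\lambda^{-K-2}$.
\end{proof}

\subsection{Instability of the lens rigidity problem}
We drop assumption (A) now. As everywhere, $(M,g)$ is a non-trapping surface with strictly convex boundary.

\begin{theorem}\label{thm_exp}
Assume that some geodesic of $g$ has conjugate points. Let $k\ge2$, $m\ge0$ and $\eps_0>0$. Then there are smooth metrics $g_j$, $\tilde g_j$, $j=1,2,\dots$, conformal to $g$, equal to $g$ near $\bo$ and $\eps_0$-close to $g$ in $C^k$, so that $0<\dist(g_j,\tilde g_j)\to0$ and
\begin{equation}\label{5.6}
\delta_m(g_j,\tilde g_j)\le\exp\left(-\dist(g_j,\tilde g_j)^{-1/(1000k)}\right).
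\end{equation}
\end{theorem}

\begin{remark}
Suppose that $\dist(g_1,g_2)\le\phi(\delta_m(g_1,g_2))$ in some $C^k$ neighborhood of $g$, with $\phi$ non-decreasing. Then \eqref{5.6} shows that $\phi(\delta)\ge|\log\delta|^{-1000k}$ for a sequence of values $\delta\to0$.
\end{remark}

\begin{remark}
The metrics in the theorem are conformal to $g$. It therefore applies to the recovery of a sound speed $c$ in $g=c^{-2}\d x^2$, with the error measured in $L^\infty$. The data are complete: they include all later arrivals and all exit directions, and any fixed number of their derivatives.
\end{remark}

\begin{proof}
By Lemma~\ref{lem_red}, we may replace $g$ by a conformal metric satisfying (A), equal to $g$ near $\bo$ and $\eps_0/2$-close to it in $C^k$. Apply Theorem~\ref{thm_loop} with $K=2k+14$, and take the pairs $(g^0,g^\pi)$ for large $N$. By (a), both metrics converge to the new $g$ in $C^k$. By (c),
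\[
\dist(g^0,g^\pi)^{-1/(1000k)}\le N^{40(2k+16)/(1000k)}\le N^{2/5}\le N/8 .
\]
Now \eqref{5.6} follows from (b).
\end{proof}

\begin{definition}
The lens rigidity problem is \textit{H\"older stable near $g$} if there are $k$, $m$, $C$ and $\mu,\eps_0>0$ so that \eqref{1.2} holds for all smooth $g_1$, $g_2$ which are equal to $g$ at the points of $\bo$ and $\eps_0$-close to $g$ in $C^k$.
\end{definition}

In the next theorem, the sufficiency is a consequence of earlier work, and the necessity is new.

\begin{theorem}\label{thm_iff}
On a non-trapping surface with strictly convex boundary, the lens rigidity problem is H\"older stable near $g$ if and only if $g$ has no conjugate points.
\end{theorem}

\begin{proof}
If $g$ has conjugate points, then \eqref{5.6} contradicts \eqref{1.2} for every choice of $k$, $m$, $C$, $\mu$ and $\eps_0$.

Let $g$ be simple. By \cite{Sh}, see also \cite{PSU13}, a symmetric $2$-tensor with zero integrals over all maximal geodesics is the symmetrized derivative of a one-form vanishing on $\bo$. For simple metrics with this property, it is proved in \cite{SU05} that for every $\mu<1$ there is $k$ so that
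\[
\dist(g_1,g_2)\le C\|d_{g_1}-d_{g_2}\|^\mu_{C(\bo\times\bo)}
\]
for all $g_1$, $g_2$ close enough to $g$ in $C^k$. Here $d_{g_i}$ is the distance function of $g_i$. Given $x\ne x'$ on $\bo$, let $\zeta$ be the initial vector of the minimizing $g_1$-geodesic from $x$ to $x'$. The $g_2$-geodesic issued from $\zeta$ has the same length and the same endpoint, up to errors $\delta_0(g_1,g_2)$. Thus $d_{g_2}(x,x')\le d_{g_1}(x,x')+C\delta_0(g_1,g_2)$. By symmetry, we get \eqref{1.2} with $m=0$.
\end{proof}

In Theorem~\ref{thm_exp}, both metrics vary. For most metrics with conjugate points, one of them can be fixed. Let $\mathcal N$ be the set of the non-simple, non-trapping metrics with strictly convex boundary in a given conformal class, with the $C^\infty$ topology. Simplicity is an open condition. Hence $\mathcal N$ is a closed subset of an open set in a Fr\'echet space, and it is a Baire space.

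\begin{corollary}\label{cor_gen}
For every $g$ in a residual subset of $\mathcal N$, there are metrics $g_j\to g$ in $C^\infty$, conformal to $g$ and equal to $g$ near $\bo$, so that
\[
\delta_j(g,g_j)<\dist(g,g_j)^j,\qquad j=1,2,\dots
\]
In particular, \eqref{1.2} fails with $g_1=g$, for all $k$, $m$ and $\mu>0$.
\end{corollary}

\begin{proof}
Let $\mathcal U_j$ consist of those $g\in\mathcal N$ for which there is $f\in C_0^\infty(M^{\rm int})$ with $\|f\|_{C^j}<1/j$, so that $e^{2f}g$ is non-trapping and
\[
\delta_j(g,e^{2f}g)<\dist(g,e^{2f}g)^j .
\]
For a fixed $f$, both sides depend continuously on $g$, where we parameterize $\partial_+SM$ by the base point and the angle. So $\mathcal U_j$ is open. It is dense by Lemma~\ref{lem_red} and Theorem~\ref{thm_loop}. Indeed, take $m=j$ and $K$ large. For $N$ large, $g^0$ lies in any prescribed $C^\infty$ neighborhood of a metric satisfying (A), and it still has conjugate points. It belongs to $\mathcal U_j$, with $f=h^\pi-h^0$. The intersection of all $\mathcal U_j$ is the required set.
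\end{proof}

\end{document}
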